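\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
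\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Rat}{\operatorname{RatCurves}^{\mathrm n}}

\begin{document}

\title[The Mori--Mukai conjecture in positive characteristic]
{Unsplit families of rational curves and the Mori--Mukai conjecture
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over an
algebraically closed field of positive characteristic. We show that $X$
is projective space if it has an extremal ray of length $n+1$. This
proves the conjecture of Mori and Mukai in all dimensions and all
positive characteristics. The same method shows that $X$ is projective
space if any two points are joined by a rational curve of degree one
with respect to a fixed ample line bundle.
\end{abstract}

\maketitle

\section*{Introduction}

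Let $X$ be a smooth projective variety of dimension $n$ over an
algebraically closed field $k$, and let $R$ be a $K_X$-negative extremal
ray of its cone of curves. The length of $R$ is the number
$$l(R)=\min\{-K_X\cdot \ell:\ \ell\subseteq X
\text{ a rational curve with } [\ell]\in R\}\,.$$
Mori's cone theorem gives $l(R)\leq n+1$ in every characteristic, and
the lines in $\PP^n$ attain this bound. Mori and Mukai conjectured that
$\PP^n$ is the only smooth Fano variety of dimension $n$ on which every
rational curve has anticanonical degree at least $n+1$.

In characteristic zero the conjecture was proved by Cho, Miyaoka and
Shepherd-Barron \cite{CMSB}; see \cite{Keb2} for a shorter proof and
\cite{FJLR} for a recent extension to singular pairs. In positive
characteristic it has remained open (see \cite{KK} and \cite{Mur}).
Kachi and Koll\'ar proved it under the additional hypothesis
$(-K_X)^n\geq (n+1)^n$ \cite[Corollary 3]{KK}. Murayama \cite{Mur} and
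Zhuang \cite{Zhu} characterized $\PP^n$ by a lower bound for a Seshadri
constant of $-K_X$, and Murayama proposed to deduce the conjecture from
such a bound.

The obstacle in characteristic $p>0$ is inseparability. The curves of
degree $n+1$ in $R$ still form a proper family of dimension $2n-2$, but
its evaluation maps may be inseparable, so we do not know that any of
these curves is free. We deal with this by lifting the family to a
purely inseparable cover $Y\to X$ of maximal degree. A study of the
positive subsheaves of all the Frobenius pull-backs $F^{e*}T_Y$ shows
that $T_Y$ is ample on a general complete intersection curve $C$. This
ampleness yields a lower bound for $-K_Y\cdot C$, which is strict as
soon as a member of the family has a cusp on $C$. Deformation theory
gives the opposite inequality. Hence cusps occur only in codimension
two, and a connectedness argument then excludes self-intersections
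altogether. From this we get $Y\cong\PP^n$. Our first result is thus
the following (Theorem \ref{cover}).

\begin{theoremintro}\label{introcover}
Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an
algebraically closed field of characteristic $p>0$. Suppose that the
space of rational curves on $X$ has a proper irreducible component whose
members join two general points of $X$. Then there exists a finite
purely inseparable morphism $\PP^n\to X$ which maps every line
birationally onto a member of this component.
\end{theoremintro}

When the curves have anticanonical degree $n+1$ we show that this
morphism is an isomorphism. This gives the main result (Theorem
\ref{main} and Corollary \ref{morimukai}).

\begin{theoremintro}\label{intromain}
Let $X$ be a smooth projective variety of dimension $n$ over an
algebraically closed field of characteristic $p>0$. If $X$ has a
$K_X$-negative extremal ray of length $n+1$, then $X\cong \PP^n$. In
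particular, a smooth Fano variety with $-K_X\cdot\ell\geq n+1$ for every
rational curve $\ell$ is isomorphic to $\PP^n$.
\end{theoremintro}

There is no restriction on $p$, and no assumption on liftability,
Frobenius splitting or the existence of free curves. We also extend to
positive characteristic a theorem of Andreatta, Ballico and Wi\'sniewski
on varieties connected by lines (Corollary \ref{lines}), a problem which
was likewise left open in \cite{KK}.

\section{Some preliminaries on unsplit families}

Throughout, $k$ is an algebraically closed field of characteristic
$p>0$, varieties are integral, and $F$ is the absolute Frobenius
morphism. We often use the same letter for a divisor class and for its
pull-backs.

Let $Y$ be a normal projective variety of dimension $n\geq 2$. By an
\emph{unsplit family} on $Y$ we mean morphisms
$$H\stackrel{\pi}{\longleftarrow}U\stackrel{\mu}{\longrightarrow}Y$$
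with the following properties: $H$ is a normal projective variety, $\pi$
is smooth and projective with fibers $\PP^1$, the morphism $\mu$ maps
every closed fiber of $\pi$ birationally onto a curve, and every curve
arises from at most finitely many fibers. These curves are the
\emph{members} of the family, and $\dim H$ is its dimension.

We write $\omega=\Omega_{U/H}$ and $T_\pi=\omega^{-1}$. We fix an ample
$\QQ$-Cartier divisor $\xi$ on $Y$ of degree one on the members. Set
$W=U\times_HU$, with projections $p_1,p_2$ and diagonal divisor
$\Delta\cong U$, and put $\mu_i=\mu\circ p_i$ and $\xi_i=\mu_i^*\xi$.
For a morphism $B\to U$ let $P_B\to B$ be the pull-back of
$p_1:W\to U$. It has the section $\Delta_B$, whose conormal bundle is
$\omega$, and it carries the morphism $\mu_2:P_B\to Y$.

\begin{lemma}\label{identities}
Let $A$ be a $\QQ$-Cartier divisor on $Y$ of degree $a$ on the members.
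Then
\begin{equation}\label{twopoint}
\mu_2^*A\sim_{\QQ}\mu_1^*A+a\,(p_1^*\omega+\Delta)\,,
\end{equation}
and the same holds with the indices interchanged. If $B\to U$ is a
morphism from a projective scheme of pure dimension $d$, then
\begin{equation}\label{segre}
\xi_2^{d+1}\cdot P_B=\sum_{i=0}^d\xi^i(\xi+\omega)^{d-i}\cdot B\,.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $A$ is Cartier. The divisor $\mu_2^*A-a\Delta$ has
degree zero on the fibers of $p_1$, so its class is a pull-back from
$U$. Restriction to $\Delta$ identifies it as $\mu^*A+a\omega$. This
gives \eqref{twopoint}. On $P_B$ we therefore have
$\xi_2=\theta+\Delta_B$, where $\theta$ is the pull-back of $\xi+\omega$
from $B$. Since $\theta^{d+1}=0$, we get
$\xi_2^{d+1}=\Delta_B\cdot\sum_i\xi_2^i\theta^{d-i}$, and $\xi_2$
restricts to $\xi$ on $\Delta_B\cong B$.
\end{proof}

The next lemma collects standard consequences of bend-and-break
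\cite{Mor}, \cite[II.5]{Kol}; the bound for $\xi^n$ is proved as in
\cite{KK}. We include the argument because we need part (1) also over
the diagonal of $Y\times Y$.

\begin{lemma}\label{basic}
An unsplit family on $Y$ has the following properties.
\begin{enumerate}
\item The morphism $(\mu_1,\mu_2):W\to Y\times Y$ is quasi-finite at
every point of $W\setminus\Delta$.
\item The line bundle $\omega$ is $\mu$-ample, and $\dim H\leq 2n-2$.
\item Suppose that $\dim H=2n-2$. Then $\mu$ is surjective with fibers
of pure dimension $n-1$. If $B$ is an irreducible component of
$\mu^{-1}(y)$, then $\mu_2:P_B\to Y$ is surjective, and it is finite
over $Y\setminus\{y\}$. Moreover $Y$ has Picard number one and
$\xi^n\leq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a $d$-dimensional subvariety of a closed fiber of $\mu$. Then
\eqref{segre} reads $\xi_2^{d+1}\cdot P_B=\omega^d\cdot B$. If $d=1$,
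then $\pi(B)$ is a curve, so $\mu_2(P_B)$ contains infinitely many
members and is a surface. Hence $\omega\cdot B>0$.

Suppose that $(\mu_1,\mu_2)$ contracts a complete curve
$Z\not\subseteq\Delta$. Then $p_1(Z)$ is a curve in a fiber of $\mu$, so
$p_1^*\omega\cdot Z>0$. As $\Delta\cdot Z\geq0$, this contradicts
\eqref{twopoint} for $A=\xi$. This proves (1).

By (1), $\mu_2:P_B\to Y$ is quasi-finite outside $\Delta_B$ for every
$B$ as above. Hence $d+1\leq n$ and $\omega^d\cdot B>0$. By the
Nakai--Moishezon criterion $\omega$ is ample on the fibers of $\mu$, and
$\dim U\leq 2n-1$. This proves (2). If $\dim U=2n-1$, then the
assertions about $\mu$ and $P_B$ in (3) follow by counting dimensions.

If $A$ has degree zero on the members, then $\mu_2^*A$ is numerically
trivial on $P_B$ by \eqref{twopoint}, and so $A\equiv0$. Thus the Picard
number is one. Finally, if $\xi^n>1$, then for suitable $m$ some divisor
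in $|m\xi|$ has multiplicity greater than $m$ at a given smooth point
$y$. It contains all members through $y$. This is impossible, since
these members cover $Y$.
\end{proof}

We recall some facts about a smooth projective variety $X$ from
\cite[II.1.2, II.2.2 and II.2.11--II.2.15]{Kol}; they hold in every
characteristic. The normalized space of rational curves $\Rat(X)$
carries a universal $\PP^1$-bundle, and every proper irreducible
component gives an unsplit family. The irreducible components of
$\Rat(X)$ correspond to those of the scheme of morphisms $\PP^1\to X$
which are birational onto their image, and the dimensions differ by $3$.
All components of a limit of rational curves in the Chow variety are
rational. Finally, for a morphism $f$ from $\PP^1$ to the smooth locus
of $Y$ we have
\begin{equation}\label{deformation}
\dim_{[f]}\Hom(\PP^1,Y)\geq \deg f^*T_Y+n\,.
\end{equation}

\section{An inseparable cover and its tangent bundle}

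In this section and the next we work in the following situation.

\begin{situation}\label{situation}
Let $X$ be a smooth projective variety of dimension $n\geq2$ over $k$.
Let $H_0$ be a proper irreducible component of $\Rat(X)$ of dimension
$2n-2$, with universal family $U_0\to H_0$. Let $\xi$ be an ample
$\QQ$-divisor on $X$ of degree one on its members.

Call a finite purely inseparable morphism $g:Y\to X$ from a normal
variety \emph{admissible} if there is a finite purely inseparable
morphism $H\to H_0$ from a normal variety such that the evaluation map
$U=U_0\times_{H_0}H\to X$ lifts to a morphism $\mu:U\to Y$. Then
$H\leftarrow U\to Y$ is an unsplit family of dimension $2n-2$, and
$g^*\xi$ has degree one on its members. Lemma \ref{basic} gives
$\deg (g)\cdot\xi^n\leq1$. We may therefore fix an admissible
$g:Y\to X$ \emph{of maximal degree}, together with such a family. We use
the notation of Section 1 for this family and write $\xi$ for $g^*\xi$.
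Let $\KK=k(Y)$, let $Y^\circ$ be the smooth locus of $Y$, and let $T$ be
the tangent bundle of $Y^\circ$.
\end{situation}

\begin{lemma}\label{maximal}
In Situation \ref{situation} the following hold.
\begin{enumerate}
\item The divisor $K_Y$ is $\QQ$-Cartier, and $-K_Y\equiv\lambda\xi$
with $\lambda\leq n+1$.
\item If $\varphi\in\KK$ is not a $p$-th power, then the relative
differential $d_{U/H}(\mu^*\varphi)$ is not zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $g$ is a homeomorphism and $X$ is smooth, every prime divisor
on $Y$ has a multiple which is the pull-back of a Cartier divisor. So
$Y$ is $\QQ$-factorial, and $-K_Y\equiv\lambda\xi$ for some $\lambda$ by
Lemma \ref{basic}. As $\mu$ is equidimensional,
$\mu^{-1}(Y\setminus Y^\circ)$ has codimension at least two in $U$.
Hence a general member $f:\PP^1\to Y$ lies in $Y^\circ$. The point
$[g\circ f]$ lies on only one component of $\Hom(\PP^1,X)$, and this
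component has dimension $2n+1$. The map $\Hom(\PP^1,Y)\to\Hom(\PP^1,X)$
is injective on closed points, so \eqref{deformation} gives
$\lambda+n\leq 2n+1$.

(2) The kernel of $d_{U/H}$ on $k(U)$ is $k(H)\,k(U)^p$. If it contains
$\mu^*\varphi$, then $\varphi^{1/p}$ lies in $k(H)^{1/p}\,k(U)$. This is
the function field of the normal variety $U'=U\times_HH'$, where $H'$ is
the normalization of $H$ in $k(H)^{1/p}$. So $U'\to Y$ lifts to the
normalization of $Y$ in $\KK(\varphi^{1/p})$, contrary to the maximality
of $\deg (g)$.
\end{proof}

By a \emph{general curve} $C\subset Y$ we mean the intersection of $n-1$
general divisors of a fixed very ample linear system. It is smooth and
irreducible, and it avoids any given closed subset of codimension two.
In particular $C\subset Y^\circ$.

We use the following properties of ample vector bundles on projective
curves \cite{Har}, \cite{Bar}. Ampleness can be tested after a finite
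surjective pull-back. It is preserved by extensions and by tensor
products. If $E\to E'$ is generically surjective and $E$ is ample, then
so is $E'$. If $E$ is ample on a smooth curve and $x$ is a point, then
$(F^{e*}E)(-x)$ is globally generated for $e\gg0$.

\begin{proposition}\label{ample}
In Situation \ref{situation} the bundle $T|_C$ is ample for a general
curve $C$.
\end{proposition}

\begin{proof}
Let $\nu:Z\to Y^\circ$ be the normalization in a finite extension of
$\KK$ inside an algebraic closure $\overline{\KK}$. Call a torsion-free
sheaf on $Z$ \emph{positive} if it restricts to an ample bundle on
$\nu^{-1}(C)$ for a general curve $C$. Closed subsets of codimension two
are irrelevant for this notion, and we remove them whenever convenient.
Every component of $\nu^{-1}(C)$ maps onto $C$ and hence, for general
$C$, meets a given dense open subset of $Z$. So positivity is preserved
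by extensions, tensor products, Frobenius pull-backs and generically
surjective homomorphisms.

Let $T_\KK=\operatorname{Der}_k(\KK)$. A subspace of
$T_\KK\otimes_\KK\overline{\KK}$ is defined over a finite extension of
$\KK$ and determines a saturated subsheaf of the corresponding $\nu^*T$.
We call the subspace positive if this subsheaf is positive. This does
not depend on the extension. A sum of positive subspaces is positive, so
there is a largest positive subspace $D$. We have to show that $D$ is
the whole space. Assume that it is not.

\emph{Step 1: there exists $\varphi\in\KK\setminus\KK^p$ such that the
linear form $d\varphi$ vanishes on $D$.}

Fix a basis of $T_\KK$, and let $b_{ij}$ be the coordinates of the basis
of $D$ in reduced echelon form. The subspace $D$ is invariant under
$\operatorname{Aut}(\overline{\KK}/\KK)$, so the $b_{ij}$ are fixed by
this group. Hence they lie in $\KK^{1/q}$ for some $q=p^e$. We choose
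$e\geq0$ minimal. Taking $q$-th powers identifies the normalization of
$Y^\circ$ in $\KK^{1/q}$ with $F^e:Y^\circ\to Y^\circ$. So $D$
corresponds to an exact sequence
$$0\longrightarrow\cD\longrightarrow F^{e*}T\longrightarrow\cQ
\longrightarrow0$$
on $Y^\circ$ in which $\cD$ is positive and has an echelon basis with
coordinates $a_{ij}=b_{ij}^q\in\KK$. Over $\KK^{1/p^{e+j}}$ the same
subspace $D$ corresponds to $F^{j*}\cD\subseteq F^{(e+j)*}T$. It follows
that
\begin{equation}\label{nohom}
\Hom(\cG,F^{j*}\cQ)=0\quad\text{for all positive }\cG
\text{ on }Y^\circ\text{ and all }j\geq0\,.
\end{equation}
Indeed, the saturation of the image of a non-zero homomorphism would be
positive. Its preimage in $F^{(e+j)*}T$ would be positive and of larger
rank than $\cD$.

Suppose that $e=0$. The Lie bracket induces a linear map
$\cD\otimes\cD\to\cQ$, which vanishes by \eqref{nohom}. The $p$-th power
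then induces a linear map $F^*\cD\to\cQ$, which vanishes as well. By
Jacobson's correspondence (see \cite{Eke}), the functions killed by the
generic fiber of $\cD$ form a field $\KK'$ with
$[\KK:\KK']=p^{\dim D}<p^n$. We take $\varphi\in\KK'\setminus\KK^p$.

Suppose that $e>0$. The canonical connection on $F^{e*}T$, for which the
pull-backs of sections of $T$ are horizontal, has the linear second
fundamental form
$$\beta:T\longrightarrow\mathcal{H}om(\cD,\cQ)\,.$$
At the generic point use the echelon basis for $\cD$ and the non-pivot
basis vectors for $\cQ$. Then the matrix entries of $\beta$ are the
forms $da_{ij}$, with $j$ running through the non-pivot columns. Pull
$\beta$ back by $F^e$ as a homomorphism of sheaves and restrict it to
$\cD\subseteq F^{e*}T$. We obtain a homomorphism
$\cD\otimes F^{e*}\cD\to F^{e*}\cQ$, which is zero by \eqref{nohom}.
This means that each linear form $da_{ij}$, extended to
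$T_\KK\otimes\overline{\KK}$, vanishes on $D$. By the minimality of $e$
some $a_{ij}$ is not a $p$-th power, and we take it as $\varphi$.

\emph{Step 2: $d_{U/H}(\mu^*\varphi)=0$.}

Let $y\in Y$ be a closed point and let $B$ be an irreducible component
of $\mu^{-1}(y)$. By Lemma \ref{basic}, $\mu_2:P_B\to Y$ is surjective
and finite over $Y\setminus\{y\}$. Over $Y^\circ$ the differential along
the members gives a non-zero homomorphism $p_2^*T_\pi\to\mu_2^*T$ on
$P_B$. By \eqref{twopoint}, with the indices interchanged, we have
$p_2^*T_\pi\sim_\QQ\xi_2+\Delta_B$ on $P_B$, and $\Delta_B$ lies over
$y$. Hence the image of this homomorphism defines a positive line in
$T_\KK\otimes\overline{\KK}$. This line is contained in $D$, so it is
killed by $d\varphi$.

Let $Y_1\subseteq Y^\circ$ be a dense open subset on which $\varphi$ is
regular. We have shown that the section $d_{U/H}(\mu^*\varphi)$ of
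$\omega$ on $\mu^{-1}(Y_1)$ vanishes along
$p_2(P_B)\cap\mu^{-1}(Y_1)$. Since $B\subseteq p_2(P_B)$, these sets
contain all closed points of $\mu^{-1}(Y_1)$ as $y$ and $B$ vary. So the
section is zero.

The two steps together contradict Lemma \ref{maximal}(2).
\end{proof}

\begin{remark}
The argument for $e=0$ goes back to Miyaoka \cite{Miy}. Foliations
arising from the instability of Frobenius pull-backs of the tangent
bundle were studied by Langer \cite{Lan}, and Shen \cite{She} used
purely inseparable quotients by foliations in his study of free rational
curves. Here it is the maximality of $Y$ which rules out a foliation.
\end{remark}

\section{A degree bound and the singularities of the members}

The differential $T_\pi\to\mu^*T$ is a section $s$ of
$\mu^*T\otimes\omega$ over $\mu^{-1}(Y^\circ)$. We call its zeros the
\emph{cusps} of the family. The following bound is the central step of
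the paper.

\begin{proposition}\label{bound}
Let $Y$ be a normal projective variety of dimension $n\geq2$ with an
unsplit family of dimension $2n-2$. Let $c:C\to Y^\circ$ be a morphism
from a smooth projective curve to the smooth locus such that $E=c^*T$ is
ample. Then
$$\deg E\geq(n+1)\deg c^*\xi\,,$$
and equality holds if and only if there is no cusp over $c(C)$.
\end{proposition}

\begin{proof}
The statement does not change if we compose $c$ with a $k$-linear
Frobenius cover of $C$. So we may assume that $E(-x)$ is globally
generated for a point $x\in C$. Choose $n$ generically independent
sections of $E(-x)$ and saturate the flag which they span. This gives a
filtration of $E$ whose quotients are line bundles of degree at least
one. Dually, $E^\vee$ has a filtration whose successive quotients are
line bundles $\cL_1,\dots,\cL_n$ of degrees $-d_i\leq-1$, and
$\deg E=\sum d_i$.

Set $V=C\times_YU$. This scheme is locally defined by $n$ equations in
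$C\times U$, and its fibers over $C$ have dimension $n-1$. So it has
pure dimension $n$ and all its components dominate $C$. Let $\eta$ be
the generic point of $C$, let $\kappa=k(C)$, and put
$\tau=\omega^{n-1}\cdot V_\eta$. Then $\tau>0$ by Lemma \ref{basic}. The
left hand side of \eqref{segre} vanishes for $B=V$ because $\dim Y=n$,
and $\xi^2=0$ on $V$. This gives
$\omega^n\cdot V=-(n+1)\tau\deg c^*\xi$. Hence
$$\delta:=c_n(E\otimes\omega)\cdot V=\omega^n\cdot V+\tau\deg E
=\tau\,\big(\deg E-(n+1)\deg c^*\xi\big)\,.$$
If $s$ has no zero on $V$, then $\delta=0$. It remains to show that
$\delta>0$ if $s$ has a zero on $V$.

\emph{First case: $s$ has no zero on $V_\eta$.}

The zeros then lie in finitely many fibers. Let $V'$ be a reduced
irreducible component of $V$, and let $\PP(E)$ be the bundle of lines in
$E$. Let $\widetilde V\subseteq V'\times_C\PP(E)$ be the closure of the
graph of the rational map given by $s$. It is the blow-up of the zero
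scheme of $s|_{V'}$; let $G$ be the exceptional divisor. Then
$\zeta=\omega-G$ is the pull-back of $\cO_{\PP(E)}(1)$, so
$\zeta^n+c_1(E)\zeta^{n-1}=0$. Also $c_1(E)\cdot G=0$, since $G$ lies in
fibers. Therefore
$$\big(\omega^n+c_1(E)\omega^{n-1}\big)\cdot V'
=\sum_{i=0}^{n-1}\omega^i\zeta^{n-1-i}\cdot G\,.$$
On $G$ the classes $\omega$ and $\zeta$ are nef and their sum is ample.
So this number is non-negative, and it is positive if $G\neq0$. Summing
over the components with their multiplicities we get $\delta>0$.

\emph{Second case: $s$ vanishes at a closed point $v$ of $V_\eta$.}

We estimate $\omega^n\cdot V$ by means of the functions on the
infinitesimal neighborhoods of $\Delta_V$ in $P=P_V$. Let
$\psi:P\to C\times Y$ be given by the projection and by $\mu_2$. Let
$\Gamma\subset C\times Y$ be the graph of $c$ and let $\cI$ be its
ideal. Set $\cL=\cO_P(-\Delta_V)$. Then $\cI\cO_P\subseteq\cL$, and the
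induced map from $\cI/\cI^2=E^\vee$ to $\cL|_{\Delta_V}=\omega$ is $s$.
By Lemma \ref{basic}, the positive-dimensional components of the fibers
of $\psi$ lie in $\Delta_V$ and $\omega$ is ample on them. So $\cL$ is
$\psi$-ample. Put
$$\cA_j=\psi_*\cL^j\subseteq\cA_0=\psi_*\cO_P
\quad\text{and}\quad\cM_m=\cA_0/\cA_m\,.$$
We have $\cI\cA_j\subseteq\cA_{j+1}$. So $\cM_m$ is killed by $\cI^m$,
and we may regard it as a coherent sheaf on $C$. Let $r(m)$ be its rank.
The higher direct images of $\cL^m$ vanish for $m\gg0$. For such $m$ the
Euler characteristic $\chi(\cM_m)$ therefore differs by a constant from
$\chi(\cO_P)-\chi(\cL^m)=\sum_{j<m}\chi(V,\omega^j)$. The same argument
applies over $\eta$, and asymptotic Riemann--Roch gives
\begin{equation}\label{asymptotic}
\chi(\cM_m)=\frac{\omega^n\cdot V}{(n+1)!}\,m^{n+1}+O(m^n)\,,\qquad
r(m)=\frac{\tau}{n!}\,m^n+O(m^{n-1})\,.
\end{equation}

Let $(\cO,\fm)$ be the local ring of $C\times Y$ at the generic point of
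$\Gamma$. It is regular of dimension $n$ and has $\kappa$ as a
coefficient field. Let $A_j$ and $M_m=A_0/A_m$ be the stalks of $\cA_j$
and $\cM_m$ at this point. Choose regular parameters
$z_1,\dots,z_n\in\fm$ adapted to the filtration of $E^\vee$, so that
$z_i$ generates $\cL_i$ generically. Choose a line bundle $\cN$ on
$C\times Y$ and a surjection $\cN^{\oplus b}\to\cA_0$, and let
$w_1,\dots,w_b$ be generators of the stalks of the $b$ summands.

Refine the $\cI$-adic filtration of $\cN^{\oplus b}/\cI^m\cN^{\oplus b}$
using the lexicographic filtrations of the symmetric powers of $E^\vee$.
We get a filtration by $\cO_C$-modules whose quotients are indexed by
the pairs $(\alpha,l)$ with $\alpha\in\ZZ_{\geq0}^n$, $|\alpha|<m$ and
$1\leq l\leq b$. The quotient with index $(\alpha,l)$ is the line bundle
$\cN|_\Gamma\otimes\cL_1^{\alpha_1}\otimes\dots\otimes\cL_n^{\alpha_n}$,
and it is generated at $\eta$ by $z^\alpha w_l$. In the image filtration
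of $\cM_m$ each quotient is either this line bundle or a torsion sheaf.
Let $S$ be the set of indices for which it is the line bundle. Then the
elements $z^\alpha w_l$ with $(\alpha,l)\in S$ give a $\kappa$-basis of
$M_m$. A torsion sheaf has $\chi\geq0$ and $|S|=r(m)$, so
\begin{equation}\label{lower}
\chi(\cM_m)\geq-\sum_{i=1}^n(d_i-1)\sum_S\alpha_i-\sum_S|\alpha|
+O(m^n)\,.
\end{equation}

The basis elements with $\alpha_i\geq j$ lie in $z_i^jM_m$, which is a
quotient of $M_{m-j}$. Hence
\begin{equation}\label{single}
\sum_S\alpha_i\leq\sum_{j=1}^m r(m-j)
=\frac{\tau}{(n+1)!}\,m^{n+1}+O(m^n)\,.
\end{equation}
The basis elements with $|\alpha|\geq j$ lie in
$\fm^jM_m\subseteq A_j/A_m$. So their number is at most
$r(m)-r(j)-\rho(j,m)$, where
$$\rho(j,m)=\dim_\kappa A_j/(\fm^jA_0+A_m)\,.$$

We claim that there is an $\epsilon>0$ with $\rho(j,m)\geq\epsilon j^n$
whenever $j$ is large and $m\geq2j$. Regard $v$ as a point of
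$\Delta_V\subset P$. Its local ring $(\cO_{P,v},\fn)$ has dimension $n$.
Let $t\in\fn$ be an equation of $\Delta_V$. The condition $s(v)=0$ says
that $\fm\cO_{P,v}\subseteq t\fn$. So for $h\leq j\leq m/2$ the
restriction map
\begin{equation}\label{jets}
A_j\longrightarrow t^j\cO_{P,v}/t^j\fn^h\cong\cO_{P,v}/\fn^h
\end{equation}
kills both $\fm^jA_0$ and $A_m$. The point $v$ is closed in
$P\times_{C\times Y}\Spec\cO$, and $\cL$ is ample on this scheme. By
Serre vanishing there is an $a\geq1$ such that
$A_i\to t^i\cO_{P,v}/t^i\fn^2$ is surjective for all $i\geq a$. Let
$j\geq a$, put $h=\lfloor j/a\rfloor$, and write $j$ as a sum of $h$
integers which are at least $a$. Sums of products of $h$ corresponding
sections realize every class in $\fn^i/\fn^{i+1}$ for $0\leq i<h$. Hence
\eqref{jets} is surjective for this $h$. The length of $\cO_{P,v}/\fn^h$
grows like a positive multiple of $h^n$, and the claim follows.

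Summing over $j$ we obtain, for some $\epsilon'>0$,
\begin{equation}\label{total}
\sum_S|\alpha|\leq\sum_{j=1}^m\big(r(m)-r(j)-\rho(j,m)\big)
\leq\frac{n\tau-\epsilon'}{(n+1)!}\,m^{n+1}+O(m^n)\,.
\end{equation}
Insert \eqref{single} and \eqref{total} in \eqref{lower} and compare
with \eqref{asymptotic}. This gives
$$\omega^n\cdot V\geq-\tau\sum_{i=1}^n(d_i-1)-n\tau+\epsilon'
=-\tau\deg E+\epsilon'\,,$$
so $\delta>0$.
\end{proof}

\begin{remark}
The class $c_n(\mu^*T\otimes\omega)$ was used by Chang and Ran \cite{CR}
and by Tseng \cite{Tse} as an obstruction to complete families of
immersed curves. In characteristic zero a theorem of Kebekus \cite{Keb1}
excludes cusps over a general point. We do not use this theorem; the
second case of the proof takes its place.
\end{remark}

\begin{corollary}\label{nocusps}
In Situation \ref{situation} we have $-K_Y\equiv(n+1)\xi$. Moreover
there is a closed subset $\Sigma\subset Y$ of codimension at least two,
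containing the singular locus, such that there is no cusp over
$Y\setminus\Sigma$.
\end{corollary}

\begin{proof}
By Proposition \ref{ample} we may apply Proposition \ref{bound} to a
general curve $C$. It gives $\lambda\geq n+1$, and Lemma \ref{maximal}
gives $\lambda\leq n+1$. So equality holds and there is no cusp over
$C$. The image of the set of cusps is closed in $Y^\circ$; let $\Sigma$
be its union with $Y\setminus Y^\circ$. Then $\Sigma$ is disjoint from
$C$, whereas $C$ meets every divisor.
\end{proof}

Next we pass from cusps to double points, in the spirit of Fulton and
Hansen \cite{FH}. We use Grothendieck's connectedness theorem
\cite[Exp.~XIII, Th\'eor\`eme 2.1]{SGA2} in the following form. Let $A$
be a complete noetherian local domain of dimension $d$, and let
$f_1,\dots,f_r$ be elements of its maximal ideal. If $V(f_1,\dots,f_r)$
is the union of two closed subsets, neither of which contains the other,
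then their intersection has dimension at least $d-r-1$.

\begin{proposition}\label{nonodes}
In Situation \ref{situation} the morphism $\mu$ is injective on every
closed fiber of $\pi$.
\end{proposition}

\begin{proof}
Since $g$ is bijective, the locus in $W$ where $\mu_1=\mu_2$ is the
preimage of the diagonal of $X\times X$. Write it as $\Delta\cup N$,
where $N$ is the union of its irreducible components other than
$\Delta$. Assume that $N\neq\emptyset$. The variety $W$ has dimension
$2n$, and the diagonal of $X\times X$ is locally defined by $n$
equations. So every component of $N$ has dimension at least $n$. By
Lemma \ref{basic}(1) it has dimension $n$ and is generically finite over
$Y$.

Suppose that a component $B$ of $N$ is disjoint from $\Delta$. Then
$p_1^*\omega$ is numerically trivial on $B$ by \eqref{twopoint}. Formula
\eqref{segre} for $p_1:B\to U$ gives $0=(n+1)\,\xi^n\cdot B$, which is
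absurd. Hence $N\cap\Delta\neq\emptyset$.

If $u\in U$ and $\mu(u)\notin\Sigma$, then $(\pi,\mu):U\to H\times Y$ is
unramified at $u$. So $\Delta$ is open in $U\times_{H\times Y}U$ near
$(u,u)$, and $(u,u)\notin N$. Thus $N\cap\Delta$ lies over $\Sigma$.

Let $W\stackrel{\sigma}{\to}W'\to X\times X$ be the Stein factorization.
Then $W'$ is a normal variety of dimension $2n$. The preimage of the
diagonal in $W'$ is $\sigma(\Delta)\cup\sigma(N)$, and both sets have
pure dimension $n$. The fibers of $\sigma$ are connected, so by Lemma
\ref{basic}(1) every point of $W\setminus\Delta$ is a whole fiber.
Therefore $\sigma(\Delta)\cap\sigma(N)=\sigma(\Delta\cap N)$. This set
is non-empty and finite over $\Sigma$, so its dimension is at most
$n-2$. At one of its closed points the completed local ring of $W'$ is a
domain of dimension $2n$, because $W'$ is a normal variety. There
$\sigma(\Delta)\cup\sigma(N)$ is defined by $n$ equations. The
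connectedness theorem says that the intersection has dimension at least
$n-1$, a contradiction.
\end{proof}

\section{The characterization of projective space}

We use the following theorem of Zhuang \cite[Theorem 1.3(1)]{Zhu}. Let
$Y$ be a normal projective variety of dimension $n$ over $k$ such that
$-K_Y$ is $\QQ$-Cartier and ample. If the Seshadri constant
$\varepsilon(-K_Y,y)$ is greater than $n$ at some smooth point $y$, then
$Y\cong\PP^n$. Here $\varepsilon(-K_Y,y)$ is the supremum of the numbers
$t$ for which $-K_Y-tG$ is nef on the blow-up of $y$, where $G$ is the
exceptional divisor.

\begin{theorem}\label{cover}
Let $X$ be a smooth projective variety of dimension $n\geq2$ over $k$,
and let $H_0$ be a proper irreducible component of $\Rat(X)$. Suppose
that its members join two general points of $X$, or equivalently that
$\dim H_0\geq2n-2$. Then there is a finite purely inseparable morphism
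$g:\PP^n\to X$ which maps every line birationally onto a member of
$H_0$.
\end{theorem}

\begin{proof}
By Lemma \ref{basic} both conditions mean that $\dim H_0=2n-2$. So we
are in Situation \ref{situation}. Choose $y\in Y\setminus\Sigma$ and a
reduced irreducible component $B$ of $\mu^{-1}(y)$, and consider
$\mu_2:P_B\to Y$. The fiber over $y$ equals $\Delta_B$ as a set by
Proposition \ref{nonodes}. It equals $\Delta_B$ as a scheme because
there is no cusp over $y$. Hence $\mu_2$ lifts to a surjective morphism
from $P_B$ to the blow-up of $y$, under which $G$ pulls back to
$\Delta_B$. By \eqref{twopoint} the class $\xi-G$ pulls back to the
pull-back of $\omega|_B$, which is nef. So $\xi-G$ is nef.

As $-K_Y\equiv(n+1)\xi$ by Corollary \ref{nocusps}, we get
$\varepsilon(-K_Y,y)\geq n+1$. Therefore $Y\cong\PP^n$, and $\xi$ is the
hyperplane class. The members of the family on $Y$ are thus lines. Every
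line occurs, since any two points are joined by a member. Each line is
mapped birationally by $g$, because $g\circ\mu$ is birational on the
fibers of $\pi$.
\end{proof}

It remains to remove the inseparable cover.

\begin{proposition}\label{descent}
Let $g:\PP^n\to X$, $n\geq2$, be a finite purely inseparable morphism
onto a smooth variety. Suppose that $g$ maps every line birationally
onto its image and that $g^*K_X\sim K_{\PP^n}$. Then $g$ is an
isomorphism.
\end{proposition}

\begin{proof}
We have to show that $\Omega_g=\Omega_{\PP^n/X}$ is zero.

\emph{Step 1: for every point $y\in\PP^n$ and a general line $\ell$
through $y$ the sheaf $\Omega_g|_\ell$ is globally generated.}

The Euler sequence identifies $H^0(\ell,T_{\PP^n}(-1)|_\ell)$ with
$k^{n+1}$. Set
$$\Lambda_\ell=\Hom(\Omega_g|_\ell,\cO_\ell(-1))
=\ker\big(k^{n+1}\to H^0(\ell,(g^*T_X)(-1)|_\ell)\big)\,.$$
If $w\in k^{n+1}$ represents a point of $\ell$, then the corresponding
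section is non-zero and tangent to $\ell$. Since $g|_\ell$ is
birational, $w\notin\Lambda_\ell$.

Identify the set of lines through $y$ with $\PP^{n-1}$. The pairs
$(\ell,[w])$ with $w\in\Lambda_\ell$ form a closed subset
$I\subseteq\PP^{n-1}\times\PP^n$, and $[w]\notin\ell$ for each of them.
So projection from $y$ in the second factor maps $I$ onto a closed
subset of $\PP^{n-1}\times\PP^{n-1}$ which misses the diagonal. The
diagonal has class $\sum_i h_1^ih_2^{n-1-i}$ and hence meets every
subvariety of dimension $n-1$. Therefore $I$ does not map onto the first
factor, and $\Lambda_\ell=0$ for a general $\ell$ through $y$. For such
a line, $\Omega_g|_\ell$ is a direct sum of a torsion sheaf and of line
bundles of non-negative degree.

\emph{Step 2: $\Omega_g$ is locally free and $c_1(\Omega_g)=0$.}

The morphism $g$ is flat. By Grothendieck--Riemann--Roch we have
$2c_1(g_*\cO)\equiv g_*(g^*K_X-K_{\PP^n})=0$. So the locally free
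algebra $g^*g_*\cO$ has degree zero on lines. It is the structure sheaf
of $\PP^n\times_X\PP^n$ over the first factor. The ideal $\cJ$ of the
diagonal is nilpotent, and we have $g^*g_*\cO=\cO\oplus\cJ$ and
$\cJ/\cJ^2=\Omega_g$.

Let $\ell$ be a line as in Step 1 and put $J=\cJ|_\ell$. Each
$J^i/J^{i+1}$ is a quotient of $\operatorname{Sym}^i(\Omega_g|_\ell)$,
so it is globally generated. Define the degree of a coherent sheaf on
$\PP^1$ as its Euler characteristic minus its rank. A globally generated
sheaf has non-negative degree, and the degree is zero only for a trivial
vector bundle. The degrees of the $J^i/J^{i+1}$ add up to $\deg J=0$.
Hence $\Omega_g|_\ell=J/J^2$ is a trivial vector bundle. As $\ell$ joins
$y$ to a general point, the fiber of $\Omega_g$ at $y$ has the generic
dimension. Since $y$ was arbitrary, $\Omega_g$ is locally free, and its
degree is zero.

\emph{Step 3: $\Omega_g=0$.}

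Let $r$ be the rank of $\Omega_g$. By Step 2, $\cF=\Omega_g^\vee$ is a
subbundle of $T_{\PP^n}$ with $c_1(\cF)=0$. We apply the classical Chern
class obstruction to such subbundles (compare \cite{GHS} and
\cite{Eke}). In terms of the hyperplane class $h$ we have
$$c(\cF)\,c(T_{\PP^n}/\cF)=(1+h)^{n+1}-h^{n+1}
=\prod_{z^{n+1}=1,\ z\neq1}\big(1+(1-z)h\big)\,,$$
where $z$ runs through complex roots of unity. The two factors on the
left have degrees at most $r$ and $n-r$. So this is an identity of
polynomials, and $c(\cF)$ is the product of exactly $r$ of the $n$
linear factors. Each number $1-z$ has positive real part, so
$c_1(\cF)=0$ forces $r=0$. Thus $g$ is \'etale and purely inseparable,
hence an isomorphism.
\end{proof}

\begin{example}
A smooth purely inseparable image of $\PP^n$ need not be a projective
space. Let $p=2$ and $n=2m-1\geq3$. The morphism
$$(x_1:\dots:x_m:y_1:\dots:y_m)\longmapsto
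\Big(\sum x_iy_i:x_1^2:\dots:x_m^2:y_1^2:\dots:y_m^2\Big)$$
is purely inseparable onto a smooth quadric $X$. Here $g^*K_X$ has
degree $-2n$, and the lines on which $\sum x_iy_i$ is a square are not
mapped birationally.
\end{example}

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n$ over $k$ with a
$K_X$-negative extremal ray $R$ of length $n+1$. Then $X\cong\PP^n$.
\end{theorem}

\begin{proof}
The case $n=1$ is clear, so let $n\geq2$. Let $H_0$ be a component of
$\Rat(X)$ which contains a curve of anticanonical degree $n+1$ with
class in $R$. The components of a limit cycle of its members are
rational, and their classes lie in $R$ because $R$ is extremal. Each of
them has degree at least $n+1$, so the limit cycle is irreducible and
reduced. Hence $H_0$ is proper. By \eqref{deformation} we have
$\dim H_0\geq2n-2$. Let $g:\PP^n\to X$ be given by Theorem \ref{cover}.
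Then $-g^*K_X$ has degree $n+1$ on lines, and $g$ is an isomorphism by
Proposition \ref{descent}.
\end{proof}

\begin{corollary}\label{morimukai}
Let $X$ be a smooth projective variety of dimension $n$ over $k$ such
that $K_X$ is not nef, for example a Fano variety. If
$-K_X\cdot\ell\geq n+1$ for every rational curve $\ell\subseteq X$, then
$X\cong\PP^n$.
\end{corollary}

\begin{proof}
By the cone theorem \cite[III.1.2]{Kol} there is a $K_X$-negative
extremal ray of length at most $n+1$. Its length is $n+1$ by assumption,
so Theorem \ref{main} applies.
\end{proof}

Over the complex numbers the next statement is due to Andreatta, Ballico
and Wi\'sniewski \cite{ABW}. It contains no hypothesis on $K_X$.

\begin{corollary}\label{lines}
Let $X$ be a smooth projective variety of dimension $n$ over $k$ with an
ample line bundle $L$. Suppose that any two points of $X$ lie on a
rational curve of $L$-degree one. Then $(X,L)\cong(\PP^n,\cO(1))$.
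\end{corollary}

\begin{proof}
We may assume $n\geq2$. The rational curves of $L$-degree one form
finitely many components of $\Rat(X)$. These are proper, since a cycle
of degree one is irreducible and reduced. The members of one of them
join two general points. Theorem \ref{cover} gives a finite morphism
$g:\PP^n\to X$ with $g^*L=\cO(1)$. Then $\deg(g)\cdot L^n=1$, so $g$ is
birational and hence an isomorphism.
\end{proof}

\begin{remark}
In characteristic zero it is enough in Corollary \ref{morimukai} that
$X$ is uniruled and that the degree bound holds for the rational curves
through a general point \cite{CMSB}. Our proof uses the properness of
the whole family, and it does not give this refinement in positive
characteristic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABW} M. Andreatta, E. Ballico and J. Wi\'sniewski,
\emph{Two theorems on elementary contractions},
Math. Ann. 297 (1993), 191--198.

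\bibitem{Bar} C. M. Barton,
\emph{Tensor products of ample vector bundles in characteristic $p$},
Amer. J. Math. 93 (1971), 429--438.

\bibitem{CR} M.-C. Chang and Z. Ran,
\emph{Dimension of families of space curves},
Compositio Math. 90 (1994), 53--57.

\bibitem{CMSB} K. Cho, Y. Miyaoka and N. I. Shepherd-Barron,
\emph{Characterizations of projective space and applications to complex
symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002), 1--88.

\bibitem{Eke} T. Ekedahl,
\emph{Foliations and inseparable morphisms},
Proc. Sympos. Pure Math. 46, Part 2 (1987), 139--149.

\bibitem{FJLR} O. Fujino, E. Jovinelly, B. Lehmann and E. Riedl,
\emph{A characterization of projective space via lengths of extremal
rays}, arXiv:2602.22192.

\bibitem{FH} W. Fulton and J. Hansen,
\emph{A connectedness theorem for projective varieties, with
applications to intersections and singularities of mappings},
Ann. of Math. 110 (1979), 159--166.

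\bibitem{GHS} H. H. Glover, W. D. Homer and R. E. Stong,
\emph{Splitting the tangent bundle of projective space},
Indiana Univ. Math. J. 31 (1982), 161--166.

\bibitem{SGA2} A. Grothendieck,
\emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de
Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{Har} R. Hartshorne, \emph{Ample vector bundles},
Publ. Math. IH\'ES 29 (1966), 63--94.

\bibitem{KK} Y. Kachi and J. Koll\'ar,
\emph{Characterizations of $\PP^n$ in arbitrary characteristic},
Asian J. Math. 4 (2000), 115--121.

\bibitem{Keb1} S. Kebekus, \emph{Families of singular rational curves},
J. Algebraic Geom. 11 (2002), 245--256.

\bibitem{Keb2} S. Kebekus,
\emph{Characterizing the projective space after Cho, Miyaoka, Mori and
Shepherd-Barron}, in: Complex geometry (G\"ottingen, 2000), Springer,
2002, 147--155.

\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties},
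Springer, 1996.

\bibitem{Lan} A. Langer,
\emph{Generic positivity and foliations in positive characteristic},
Adv. Math. 277 (2015), 1--23.

\bibitem{Miy} Y. Miyaoka,
\emph{Deformations of a morphism along a foliation and applications},
Proc. Sympos. Pure Math. 46, Part 1 (1987), 245--268.

\bibitem{Mor} S. Mori,
\emph{Projective manifolds with ample tangent bundles},
Ann. of Math. 110 (1979), 593--606.

\bibitem{Mur} T. Murayama,
\emph{Frobenius--Seshadri constants and characterizations of projective
space}, Math. Res. Lett. 25 (2018), 905--936.

\bibitem{She} M. Shen,
\emph{Foliations and rational connectedness in positive characteristic},
J. Algebraic Geom. 19 (2010), 531--553.

\bibitem{Tse} D. Tseng, \emph{Complete families of immersed curves},
arXiv:1711.00531.

\bibitem{Zhu} Z. Zhuang,
\emph{Fano varieties with large Seshadri constants in positive
characteristic}, Math. Z. (2021); numbering as in arXiv:1707.02682.

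\end{thebibliography}

\end{document}
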